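\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
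\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title{Spherical objects on local projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

The aim of this work is to determine the symmetries of the derived
category of the \emph{local projective space} $Y$, the total space of
the canonical bundle of $\bP^n$. This is the simplest Calabi--Yau
variety in which a divisor contracts to a point. Mirror symmetry
predicts an action on $D^b(Y)$ of the fundamental group of a sphere
with two punctures and one orbifold point of order $n+1$, that is, of
the free product $\bZ*\bZ/(n+1)$. One puncture gives the tensor product
with $\cO_Y(1)$. The other gives the twist of Seidel and Thomas
\cite{ST} along a \emph{spherical object}, the structure sheaf of the
zero section.

Every spherical object defines such a twist. So one is led to ask
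whether there are spherical objects besides those obtained from the
zero section by this group, and whether there are autoequivalences
besides this group, the shifts and the automorphisms of $Y$.

Problems of this kind have been solved in several situations where the
contracted subvarieties are curves. The case $n=1$ is part of the work
of Ishii, Ueda and Uehara \cite{IU,IUU} on surface singularities of
type $A$. For the null categories of Kleinian singularities and of
threefold flops, see \cite{BDL} and \cite{HW}. The local projective
plane was studied by Bayer and Macr\`\i\ \cite{BM}. They determined the
autoequivalences that preserve a distinguished component of the space
of stability conditions, and they conjectured that all autoequivalences
do. Their method rests on the description of stable sheaves on $\bP^2$
by Dr\'ezet and Le Potier. For $n\geq 3$, we know of no earlier
classification, either of spherical objects or of autoequivalences.

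We answer both questions here, for all $n$: there are no further
spherical objects, and no further autoequivalences. Every spherical
object has a unique normal form, and the action of $\bZ*\bZ/(n+1)$ is
faithful.

The proof does not use stability conditions. It is well known that a
rigid object inherits the continuous symmetries of the ambient variety
(see e.g.\ \cite{Polishchuk} Lemma 2.2). We show that it inherits
certain \emph{non-commutative} symmetries as well. These form a quotient
of the universal Hopf algebra of the polynomial ring, introduced by
Manin \cite{Manin}. Raedschelders and Van den Bergh \cite{RVdB} showed
that the simple comodules of Manin's algebra are indexed by words, in
place of dominant weights. We do not need their results, but the same
phenomenon is at work here. We attach to the cohomology of a spherical
object a finite set of words, and the longest ones span a lattice
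polytope which is additive under tensor products. Since a spherical
object has only two self-extensions, its longest words must cancel in
the complex that computes them. This singles out a twist that makes the
words shorter.

\section{Main definitions and results}

We refer to \cite{Huybrechts} for derived categories and spherical
twists, and to \cite{Montgomery} for Hopf algebras.

\begin{notation} (on varieties and modules).
We work over an algebraically closed field $k$ of characteristic zero.
Fix $n\geq 1$ and put $N=n+1$. Let $V$ be a vector space with basis
$x_1,\ldots,x_N$, let $S=k[x_1,\ldots,x_N]$ be its symmetric algebra,
and let $\fm=SV$. We grade $S$ by the degree \emph{modulo $N$}, and we
put $R=S_0$. The total space $Y$ of the canonical bundle of
$\bP^n=\Proj S$ is the blow-up of $\Spec R$ at its vertex. The
exceptional divisor is the zero section $Z$.

A \emph{module} is a $\bZ/N$-graded $S$-module $M=\bigoplus_j M_j$.
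Modules form an abelian category $\cA$, which is also the category of
modules over $\Lambda=\End(\cO_Y\oplus\cdots\oplus\cO_Y(n))$. A module
is \emph{finite} if it is finite-dimensional and killed by a power of
$\fm$. A \emph{finite complex} is a bounded complex of finite modules.
We denote by $s_j$ the module $k$ placed in degree $j$, and by $\tau$
the shift of the grading such that $\tau(s_j)=s_{j+1}$.

The functor $\mathcal F\mapsto\bigoplus_{j=0}^n R\Gamma(Y,\mathcal F(-j))$,
with the $j$-th summand in degree $-j$, identifies the bounded derived
category $D^b(Y)$ of coherent sheaves with that of finitely generated
modules (see \cite{Bridgeland}). It sends $\Omega^j_Z(j)[j]$ to
$s_{-j}$. The complexes supported on $Z$ correspond to those with
finite cohomology. They form a subcategory $\cD$, which is the bounded
derived category of finite modules.
\end{notation}

\begin{definition}
An object $X$ of $D^b(Y)$ is \emph{spherical} if $\Hom^i(X,X)$ has
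dimension $1$ for $i=0,N$, and is zero for all other $i$.
\end{definition}

Such an object lies in $\cD$. Indeed, $R$ acts on $X$ by scalars, so
that $X$ is supported on a fiber of $Y\to\Spec R$. Suppose that this
fiber is a point $y$. There is a non-zero map from the top cohomology
sheaf of $X$ to the bottom one. Since $\Hom^{<0}(X,X)=0$, it follows
that $X$ is a shifted sheaf. Hence $X$ is a shift of $\cO_y$, which
contradicts $\Hom^1(X,X)=0$.

\begin{notation} (on functors).
We denote by $\Aut D^b(Y)$ the group of autoequivalences of
Fourier--Mukai type, that is, the group of isomorphism classes of
invertible complexes of $\Lambda$-bimodules. A spherical object $X$
defines an element $T_X$ of this group, with
$$
T_X(X')=\Cone\bigl(X\otimes\Hom^*(X,X')\to X'\bigr).
$$
One has $T_X(X)\simeq X[1-N]$ and
$\Theta T_X\Theta^{-1}\simeq T_{\Theta(X)}$ for all $\Theta$ in the
group. The $s_j$ are spherical. We put $T_j=T_{s_j}$, and we denote by
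$\Gamma$ the group generated by the $T_j$ $(j\in\bZ/N)$.
\end{notation}

The first main result (Theorem \ref{classification} and Corollary
\ref{geometric}) lists the spherical objects.

\medskip

\noindent
{\bf Theorem.}
\emph{Every spherical object of $D^b(Y)$ can be written uniquely as
$$
T_{i_1}^{e_1}\cdots T_{i_m}^{e_m}(s_j)[r],
$$
where $m\geq0$, $r\in\bZ$, the exponents are non-zero integers, and any
two consecutive terms of the sequence $i_1,\ldots,i_m,j$ are distinct.\\
In particular, every spherical object is obtained from $\cO_Z$ by the
group generated by $T_{\cO_Z}$, the tensor product with $\cO_Y(1)$, and
the shift.}

\medskip

The second main result (Proposition \ref{simples}, Theorem \ref{group}
and Corollary \ref{geometric}) describes the autoequivalences.

\medskip

\noindent
{\bf Theorem.}
\emph{One has
$$
\Aut D^b(Y)\simeq \bZ\times(\bZ*\bZ/N)\times\Aut(Y).
$$
The first factor is generated by the shift, and the second one by
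$T_{\cO_Z}$ and the tensor product with $\cO_Y(1)$.\\
Moreover, any $k$-linear exact autoequivalence of $\cD$ fixes every
$s_j$, and hence preserves the standard $t$-structure, after composition
with a unique element of $\bZ\times(\bZ*\bZ/N)$.}

\medskip

For $n=2$, the second factor is the congruence subgroup $\Gamma_1(3)$,
and this is the description expected in \cite{BM}.

\section{Symmetries of spherical objects}

\subsection{A non-commutative symmetry of the polynomial ring}

We will show that spherical objects are equivariant for certain Hopf
algebras. We first fix conventions, since the order of the factors in a
tensor product will matter.

A \emph{symmetry algebra} is a Hopf algebra $H$ with bijective antipode,
together with a right coaction $\rho:S\to S\otimes H$ which is an
algebra homomorphism and sends $V$ to $V\otimes H$. The coordinate ring
of any closed subgroup of $\GL(V)$ is an example. Let $\cA^H$ be the
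category of modules $M$ with a right coaction of $H$ on each $M_j$, such
that the multiplication $S\otimes M\to M$ is colinear.

Let $\sigma$ be the inverse of the antipode. If $W$ is a
finite-dimensional comodule with $\rho(e_j)=\sum_i e_i\otimes c_{ij}$,
then $W^\vee$ denotes the dual space with the coaction
$\rho(e^j)=\sum_i e^i\otimes\sigma(c_{ji})$. The evaluation
$W\otimes W^\vee\to k$ is colinear, and
$(W\otimes W')^\vee=W'^\vee\otimes W^\vee$. We identify $\Hom_k(W,W')$
with $W^\vee\otimes W'$. Then a map $U\to\Hom_k(W,W')$ is colinear if
and only if the corresponding map $W\otimes U\to W'$ is.

We regard $\wedge^aV$ as the space of alternating tensors. It is a
subcomodule of $V^{\otimes a}$, being the common kernel of the maps that
multiply two adjacent factors in $S$. So the inclusions
$\wedge^{a+b}V\subseteq\wedge^aV\otimes\wedge^bV$ are colinear. We put
$D=\wedge^NV$.

\begin{definition}
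Let $F=k\langle u_1,\ldots,u_n,d,d^{-1}\rangle$ be the algebra freely
generated by the $u_i$ and an invertible element $d$. It is a Hopf
algebra for
$$
\Delta(d)=d\otimes d,\quad \Delta(u_i)=1\otimes u_i+u_i\otimes d,\quad
\varepsilon(d)=1,\quad\varepsilon(u_i)=0;
$$
one has $\sigma(d)=d^{-1}$ and $\sigma(u_i)=-d^{-1}u_i$. We make $F$ a
symmetry algebra by
$$
\rho(x_i)=x_i\otimes1\quad(i\leq n),\qquad
\rho(x_N)=x_N\otimes d+\sum_{i=1}^n x_i\otimes u_i.
$$
\end{definition}

This does define a homomorphism on $S$, since all the $\rho(x_i)$ but
one are central in $S\otimes F$. A basis of $F$ consists of the
\emph{words}
\begin{equation}\label{word}
w=d^{k_0}u_{i_1}d^{k_1}\cdots u_{i_m}d^{k_m}\qquad(k_0,\ldots,k_m\in\bZ).
\end{equation}
We call $\ell(w)=m$ the \emph{length} of $w$, and $k_0$, $k_m$ its
\emph{initial} and \emph{final exponents}. We put $|w|=k_0+\cdots+k_m$.
For an $F$-comodule, we write $\rho(v)=\sum_w\rho_w(v)\otimes w$.

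Killing the $u_i$ yields a quotient Hopf algebra
$\pi:F\to F_0=k[d,d^{-1}]$. An $F_0$-coaction is a $\bZ$-grading, that
we call the \emph{height}. Thus $x_N$ has height $1$, and the other
$x_i$ have height $0$. One has
$(\pi\otimes1)\Delta(w)=d^{|w|}\otimes w$ and
$(1\otimes\pi)\Delta(w)=w\otimes d^{|w|+\ell(w)}$. By coassociativity,
it follows that in any $F$-comodule
\begin{equation}\label{height}
\rho_w\text{ sends height }|w|+\ell(w)\text{ to height }|w|,
\text{ and kills all other heights.}
\end{equation}

\subsection{Models and Koszul complexes}

\begin{definition}
An \emph{$H$-model} of $X\in\cD$ is a finite complex $M$ in $\cA^H$,
together with an isomorphism $M\simeq X$ in $\cD$.
\end{definition}

The finiteness requirement is harmless, by the following standard
argument.

\begin{lemma}\label{finite}
Any bounded complex $M$ in $\cA^H$ with finite cohomology is isomorphic
in $D^b(\cA^H)$ to a finite complex.
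\end{lemma}

\begin{proof}
Comodules are locally finite, so that every object of $\cA^H$ is a
directed union of subobjects which are finitely generated over $S$.
Choosing such subobjects by descending induction on the cohomological
degree, we replace $M$ with a quasi-isomorphic subcomplex with finitely
generated terms.

Suppose that $M^p$ is finite for $p<q$. Then the module of cycles in
$M^q$ is finite. By the Artin--Rees lemma, it meets $\fm^rM^q$ trivially
for large $r$. So $\fm^rM^q$ and its image in $M^{q+1}$ form an acyclic
subcomplex in $\cA^H$. We divide by it, and pass to $q+1$.
\end{proof}

For a finite complex $M$, let $P(M)=S\otimes\wedge^\bullet V\otimes M$
be its Koszul resolution. If $M'$ is another finite complex, then
$\Hom^*(M,M')$ is the cohomology of
\begin{equation}\label{koszul}
K(M,M')=\Hom_{\cA}(P(M),M')=\bigoplus_{j\in\bZ/N}\,\bigoplus_{a=0}^N
M_j^\vee\otimes(\wedge^aV)^\vee\otimes M'_{j+a}[-a].
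\end{equation}
Up to signs, the differential is the sum of those of $M$ and $M'$, and
of two maps $\partial'$, $\partial''$. They send
$\varphi:\wedge^aV\otimes M_j\to M'_{j+a}$ to the compositions
\begin{align*}
\partial'\varphi&:\wedge^{a+1}V\otimes M_j\to
V\otimes\wedge^aV\otimes M_j\to V\otimes M'_{j+a}\to M'_{j+a+1},\\
\partial''\varphi&:\wedge^{a+1}V\otimes M_{j-1}\to
\wedge^aV\otimes V\otimes M_{j-1}\to\wedge^aV\otimes M_j\to M'_{j+a}.
\end{align*}
No tensor factors are permuted in these formulas. Hence, if $M$ and $M'$
are complexes in $\cA^H$, then so is $P(M)$, and $K(M,M')$ is a complex
of $H$-comodules.

We give $s_i$ the trivial coaction, and we denote by
$$
K^+_i(M)=\bigoplus_{a=1}^N(\wedge^aV)^\vee\otimes M_{i+a}[-a]
$$
the kernel of the projection $K(s_i,M)\to M_i$. For $X\in\cD$
represented by $M$, we put
$$
W_j(X)=H^*(M_j).
$$
From now on, $H^*$ and $\Hom^*$ denote the direct sums over all
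cohomological degrees, and we disregard that grading unless it is
mentioned.

\begin{lemma}\label{twist}
An $H$-model $M$ of $X$ yields an $H$-model of $T_iX$, with isomorphisms
of comodules
$$
W_i(T_iX)\simeq H^*(K_i^+(M)),\qquad W_j(T_iX)\simeq W_j(X)\quad(j\neq i).
$$
The underlying linear maps are natural in $X$ and do not depend on $H$.
\end{lemma}

\begin{proof}
The object $T_iX$ is the cone of the evaluation map
$P(s_i)\otimes K(s_i,M)\to M$, a morphism of complexes in $\cA^H$. Apply
Lemma \ref{finite} to this cone. The complex $P(s_i)_j$ is acyclic for
$j\neq i$, and the inclusion $k\to P(s_i)_i$ is a colinear
quasi-isomorphism. So the part of degree $j\neq i$ of the cone is
quasi-isomorphic to $M_j$, and the part of degree $i$ to the cone of
$K(s_i,M)\to M_i$.
\end{proof}

\begin{lemma}\label{unique}
Let $M$, $M'$ be two $H$-models of a spherical object $X$. Then there is
a one-dimensional comodule $C$ such that the identity of $W_j(X)$ is a
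comodule isomorphism $H^*(M_j)\otimes C\simeq H^*(M'_j)$, for all $j$.
\end{lemma}

\begin{proof}
Take $C=H^0(K(M,M'))$, the line spanned by the identity of $X$. The
summands with $a=0$ in \eqref{koszul} yield colinear chain maps
$M_j\otimes K(M,M')\to M'_j$, which induce the required isomorphisms.
\end{proof}

\subsection{Existence of models}

We begin with tori. In that case, the result is a variant of
\cite{Polishchuk} Lemma 2.2.

\begin{lemma}\label{torus}
A spherical object $X$ has an $\cO(A)$-model for every maximal torus $A$
of $\GL(V)$.
\end{lemma}

\begin{proof}
Represent $X$ by a finite complex $M$. For $t\in A$, let $M^t$ be $M$
with the action of $S$ twisted by $t$. The complexes $K(M,M^t)$ are the
fibers of a complex of vector bundles on $A$. As $\Hom^1(X,X)=0$, the
cocycle $P(M)\to M$ extends to a family of cocycles $P(M)\to M^t$ for
$t$ near $1$. These are quasi-isomorphisms on a neighborhood of $1$.
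Hence $M\simeq M^t$ in $\cD$ for some $t$ such that evaluation at $t$
embeds the character group of $A$ in $k^*$; indeed, such points are
dense in $A$.

Let $\hat P$ be the minimal $\bZ/N$-graded free resolution of $M$ over
the completion $\hat S$. We obtain an automorphism $\varphi$ of this
complex such that $\varphi(fp)=t(f)\varphi(p)$ for $f\in\hat S$. It acts
on the finite-dimensional complexes $\hat P/\fm^r\hat P$, and its
semisimple part satisfies the same identity. So we may assume that each
term of $\hat P$ has a basis of homogeneous eigenvectors of $\varphi$.

In these bases, the non-zero entries of the differential are
eigenvectors of $t$ in $\hat S$, hence polynomials. Thus the bases span
a complex $Q$ of free $S$-modules, graded by the eigenvalues of
$\varphi$. Choose representatives of the cosets of the character group
in $k^*$; this turns that grading into an action of $A$. The cohomology
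of $Q$ is finitely generated and $A$-equivariant, and its completion is
finite. Hence it is finite, and $Q\to\hat P$ is a quasi-isomorphism. We
conclude by Lemma \ref{finite}.
\end{proof}

\begin{proposition}\label{existence}
Every spherical object $X$ has an $F$-model.
\end{proposition}

\begin{proof}
For $M$ in $\cA^{F_0}$, let $M^{(p)}$ be its part of height $p$, and put
$$
\Phi M=\bigoplus_w M^{(|w|)}\otimes w\ \subseteq\ M\otimes F.
$$
We let $S$ act through $\rho:S\to S\otimes F$, and $F$ coact by
$1\otimes\Delta$. This defines an exact functor
$\Phi:\cA^{F_0}\to\cA^F$. The summand indexed by $w$ has height
$|w|+\ell(w)$. By \eqref{height}, $\Phi$ is right adjoint to the
forgetful functor: the unit is the coaction, and the counit is the
surjection $\varepsilon=1\otimes\varepsilon:\Phi M\to M$. Both functors
being exact, the adjunction passes to derived categories.

Let $\Phi^{\geq l}M$ be the sum of the summands with $\ell(w)\geq l$.
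This is a subobject in $\cA^{F_0}$, and $\Psi M=\Phi^{\geq1}M$ is the
kernel of $\varepsilon$. Write $M\langle l\rangle$ for $M$ with its
heights raised by $l$. For any word $w$ of length $l$ with $|w|=0$, the
map $v\mapsto v\otimes d^pw$ $(v\in M^{(p)})$ is $S$-linear modulo
longer words. These maps identify $\Phi^{\geq l}M/\Phi^{\geq l+1}M$ with
a direct sum of copies of $M\langle l\rangle$. Moreover, if the heights
of $M$ are at least $h$, then those of $\Phi^{\geq l}M$ are at least
$h+l$.

Now let $M$ be an $F_0$-model of $X$; it exists by Lemma \ref{torus}. We
claim that in $D^b(\cA^{F_0})$,
\begin{equation}\label{vanishing}
\Hom^i(M,\Psi^rM\langle l\rangle)=0\qquad
\text{for } i\leq1,\quad r,l\geq0,\quad r+l\geq1.
\end{equation}
For $r=0$, this holds since $\Hom^i(X,X)$ is the sum of the
$\Hom^i(M,M\langle l\rangle)$ over $l\in\bZ$. The complex
$\Psi^{r+1}M\langle l\rangle$ has a descending filtration whose
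quotients are direct sums of copies of $\Psi^rM\langle l+l'\rangle$,
$l'\geq1$. As $P(M)$ is finitely generated, $\Hom^i(M,-)$ commutes with
these sums, and it vanishes on the terms of the filtration of
sufficiently large height. So the claim follows by induction on $r$.

Next we construct objects $I_r$ of $D^b(\cA^F)$, for $r\geq1$, such that
$$
I_r\simeq M\oplus\Psi^rM[1-r]\quad\text{in }D^b(\cA^{F_0}).
$$
Put $I_1=\Phi M$; the extension of $M$ by $\Psi M$ splits by
\eqref{vanishing}. Given $I_r$, let $p$ be the projection to the second
summand. By adjunction, $p=\varepsilon\circ\tilde p$ for a morphism
$\tilde p:I_r\to\Phi\Psi^rM[1-r]$ in $D^b(\cA^F)$. Put
$I_{r+1}=\Cone(\tilde p)[-1]$. The octahedral axiom yields a triangle
$$
I_{r+1}\to M\to\Psi^{r+1}M[1-r]
$$
in $D^b(\cA^{F_0})$. Its second arrow vanishes by \eqref{vanishing}, so
that $I_{r+1}$ has the required form.

Suppose that $M$ lies in cohomological degrees $[\alpha,\beta]$. Then
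$\Psi^rM[1-r]$ lies in degrees at least $\alpha+r-1$. For large $r$, the
truncation of $I_r$ in degrees at most $\beta$ is therefore an object of
$D^b(\cA^F)$ whose underlying complex is isomorphic to $X$. It remains
to apply Lemma \ref{finite}.
\end{proof}

\section{Words and polytopes}

\subsection{Supports}

We will attach a lattice polytope to any vector space that carries all
the symmetries of the preceding section at once.

Let $\cW$ be the category of finite-dimensional vector spaces equipped
with a coaction of $F$, and with a coaction of $\cO(A)$ for every
maximal torus $A$ of $\GL(V)$. \emph{No compatibility between these
coactions is required.} Morphisms are the maps that are colinear for all
of them. This is an abelian category whose objects have finite
composition series. It has an exact tensor product, and an exact duality
$W\mapsto W^\vee$ which preserves simple objects.

The characters of the diagonal torus form the lattice $\bZ^N$, where
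$x_i$ has weight $\epsilon_i$. For $\mu\in\bZ^N$, let $\pi_\mu$ be the
projector to the $\mu$-weight space. The pairs $\gamma=(w,\mu)$ form a
monoid under $(w,\mu)(w',\mu')=(ww',\mu+\mu')$. Each of them defines an
operator $\rho_\gamma=\rho_w\circ\pi_\mu$ on every object of $\cW$. On a
tensor product, one has
\begin{equation}\label{product}
\rho_\gamma=\sum_{\gamma_1\gamma_2=\gamma}
\rho_{\gamma_1}\otimes\rho_{\gamma_2}.
\end{equation}

\begin{definition}
The \emph{support} $\Supp W$ of $W\in\cW$ is the set of those $\gamma$
such that $\rho_\gamma$ is non-zero on some composition factor of $W$.
The \emph{words of $W$} are the first components of its elements. The
\emph{length} $\ell(W)$ is the largest length of these words.
\end{definition}

The support is finite. It is non-empty if $W\neq0$, since the identity
is a linear combination of the $\rho_\gamma$. We put $\ell(0)=-\infty$.
By \eqref{height}, a one-dimensional object has a single word, which is
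a power of $d$. For example, the word of $D$ is $d$.

For $w$ as in \eqref{word}, one has $\sigma(w)=\pm w^\vee$, where
\begin{equation}\label{dual}
w^\vee=d^{-k_m-1}u_{i_m}\cdots d^{-k_1-1}u_{i_1}d^{-k_0}.
\end{equation}
The operator $\rho_{w^\vee}$ on $W^\vee$ is the transpose of $\rho_w$,
up to sign. So the words of $W^\vee$ are the $w^\vee$, where $w$ is a
word of $W$. In particular, $\ell(W^\vee)=\ell(W)$.

An \emph{exact triangle} in $\cW$ is a periodic exact sequence
$E'\to E\to E''\to E'$. We say that $E$ is \emph{built from}
$E_1,\ldots,E_r$ if there are objects $0=G_0,G_1,\ldots,G_r=E$ and exact
triangles $G_{s-1}\to G_s\to E_s\to G_{s-1}$.

\begin{lemma}\label{triangle}
In an exact triangle, the support of each term is contained in the union
of the other two. If $E$ is built from $E_1,\ldots,E_r$, then $\Supp E$
is contained in the union of the $\Supp E_s$, and it contains every
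element that lies in exactly one of them.
\end{lemma}

\begin{proof}
Each composition factor of one term of an exact triangle occurs in one
of the other two. The second assertion follows by induction on $r$.
\end{proof}

\subsection{Tensor products}

\begin{lemma}\label{tensor}
For $W,W'\in\cW$, one has
$\Supp(W\otimes W')\subseteq\Supp W\cdot\Supp W'$. An element that has a
unique expression as $\gamma\gamma'$, with $\gamma\in\Supp W$ and
$\gamma'\in\Supp W'$, belongs to $\Supp(W\otimes W')$.
\end{lemma}

\begin{proof}
The object $W\otimes W'$ has a filtration with quotients $L\otimes L'$,
where $L$ and $L'$ run over the composition factors of $W$ and $W'$.
Together with \eqref{product}, this gives the first assertion.

For the second one, choose $L$ and $L'$ on which $\rho_\gamma$ and
$\rho_{\gamma'}$ are non-zero. Then
$\rho_{\gamma\gamma'}=\rho_\gamma\otimes\rho_{\gamma'}$ on
$L\otimes L'$. Let $H_1,\ldots,H_r$ be a sequence of Hopf algebras taken
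among $F$ and the $\cO(A)$, with repetitions allowed. Put
$B=H_1\otimes\cdots\otimes H_r$. This ring has no zero divisors: it is
contained in the group algebra of a product of free groups and lattices,
and such a group has a bi-invariant total order.

For $U\in\cW$, the coaction of $H_s$ is a matrix
$C_s(U)\in\End_k(U)\otimes H_s$. Put
$$
C(U)=C_1(U)\cdots C_r(U)\in\End_k(U)\otimes B.
$$
Distinct tensor factors of $B$ commute, so that $C(L\otimes L')$ is the
Kronecker product of $C(L)$ and $C(L')$. Hence we have in $B$:
\begin{equation}\label{trace}
\Tr\bigl(\rho_{\gamma\gamma'}C(L\otimes L')\bigr)=
\Tr\bigl(\rho_\gamma C(L)\bigr)\,\Tr\bigl(\rho_{\gamma'}C(L')\bigr).
\end{equation}

Applying linear forms on $H_s$ to $C_s(U)$, one obtains a subspace of
$\End_k(U)$ containing the identity. The corresponding subspace for
$C(U)$ is the product of these $r$ subspaces. Since $L$ and $L'$ are
simple, Burnside's theorem allows us to choose the sequence so that this
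product is all of $\End_k(U)$, for both $U=L$ and $U=L'$. Then the right
side of \eqref{trace} is non-zero. But the left side is the sum of the
analogous traces on the composition factors of $L\otimes L'$. So
$\rho_{\gamma\gamma'}$ is non-zero on one of them.
\end{proof}

\begin{definition}
Let $W\in\cW$ have length $m\geq0$. Identify a pair $(w,\mu)$, where $w$
is the word \eqref{word}, with the point
$$
(k_0,i_1,k_1,\ldots,i_m,k_m;\mu)\in\bR^{2m+1}\times\bR^N.
$$
The \emph{polytope} $\Pi(W)$ is the convex hull of the elements of
length $m$ of $\Supp W$.
\end{definition}

Given two lengths $m$ and $m'$, we embed $\bR^{2m+1}$ and $\bR^{2m'+1}$
in $\bR^{2(m+m')+1}$ by means of the first and the last coordinates,
respectively. They overlap in the single coordinate $k_m$. The product
of two pairs then becomes the sum of the corresponding points.

\begin{proposition}\label{minkowski}
For non-zero $W,W'\in\cW$, one has
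$$
\ell(W\otimes W')=\ell(W)+\ell(W')\quad\text{and}\quad
\Pi(W\otimes W')=\Pi(W)+\Pi(W').
$$
\end{proposition}

\begin{proof}
An element of length $\ell(W)+\ell(W')$ in $\Supp W\cdot\Supp W'$ can
only be a product of elements of maximal lengths. Moreover, a vertex of
a Minkowski sum has a unique expression as a sum of points of the two
summands, and these points are vertices. So the assertions follow from
Lemma \ref{tensor}.
\end{proof}

\begin{lemma}\label{exterior}
For $0<a<N$, the object $(\wedge^aV)^\vee$ has length $1$. The elements
of length $1$ of its support are the pairs
$$
\Bigl(d^{-1}u_i,\,-\sum_{s\in I}\epsilon_s\Bigr),\quad\text{where}\quad
i\in I\subseteq\{1,\ldots,n\},\quad |I|=a.
$$
\end{lemma}

\begin{proof}
The maximal tori generate $\GL(V)$, so that $\wedge^aV$ and its dual are
simple in $\cW$. Let $(x_I)$ be the standard basis of $\wedge^aV$. For
subsets $I,I'$ of $\{1,\ldots,n\}$ with $a$ and $a-1$ elements, one has
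$\rho(x_I)=x_I\otimes1$ and
$$
\rho(x_{I'}\wedge x_N)=(x_{I'}\wedge x_N)\otimes d+
\sum_{i=1}^n(x_{I'}\wedge x_i)\otimes u_i.
$$
So the words of $\wedge^aV$ are $1$, $d$ and the $u_i$. The transpose of
$\rho_{u_i}$ is non-zero on the dual basis vector of $x_I$ exactly when
$i\in I\subseteq\{1,\ldots,n\}$.
\end{proof}

\section{Spherical objects}

\subsection{The peak}

We will apply the polytopes of the preceding section to the Koszul
complex of a spherical object $X$.

A \emph{marking} of $X$ is the choice of an $F$-model, and of an
$\cO(A)$-model for every maximal torus $A$. Markings exist by Lemma
\ref{torus} and Proposition \ref{existence}, and each of them makes the
$W_j(X)$ into objects of $\cW$.

More generally, consider a subquotient of the complex \eqref{koszul}
formed by a fixed set of summands $(j,a)$. Its cohomology is a functor
of $M$ and $M'$ which inverts quasi-isomorphisms, hence a functor on
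$\cD^{\rm op}\times\cD$. The long exact sequences and the K\"unneth
isomorphisms between such functors are natural, and they are colinear
when computed on $H$-models. So, once $X$ is marked, these spaces and
maps for the pairs $(X,X)$ and $(s_i,X)$ are objects and morphisms of
$\cW$. Likewise, by Lemma \ref{twist}, a marking of $X$ induces one of
$T_iX$, for which the isomorphisms of that lemma hold in $\cW$.

By Lemma \ref{unique}, a change of marking replaces $W_j(X)$ with
$W_j(X)\otimes C$, where $\dim C=1$. This multiplies all its words on
the right by a power of $d$. Thus, \emph{the length of $W_j(X)$, and the
initial exponents of its words of any given positive length, depend only
on $X$.} We put
$$
\ell(X)=\max_j\ \ell(W_j(X)).
$$
Finally, $\Hom^*(X,X)$ is a sum of two one-dimensional objects, so that
\begin{equation}\label{small}
\ell(\Hom^*(X,X))=0.
\end{equation}

\begin{proposition}\label{peak}
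For any spherical object $X$, there is a unique $i\in\bZ/N$ such that
$\ell(W_i(X))=\ell(X)$. If $\ell(X)=0$, then $X$ is a shift of $s_i$.
\end{proposition}

\begin{proof}
Put $m=\ell(X)$ and $W_j=W_j(X)$. Filtering \eqref{koszul} by $a$, we
see that $\Hom^*(X,X)$ is built from the objects
$$
E_a=\bigoplus_j W_j^\vee\otimes(\wedge^aV)^\vee\otimes W_{j+a}
\qquad(0\leq a\leq N).
$$
By Proposition \ref{minkowski}, the summand $(j,a)$ has length at most
$2m+1$. Equality holds exactly when $0<a<N$ and
$\ell(W_j)=\ell(W_{j+a})=m$. Suppose that two of the $W_j$ have length
$m$, so that such summands exist.

The polytope of such a summand is
$\Pi(W_j^\vee)+\Pi((\wedge^aV)^\vee)+\Pi(W_{j+a})$. Consider the linear
form
$$
f=i_{m+1}+N\sum_{s=1}^N s\,\mu_s,
$$
where $i_{m+1}$ is the index of the middle letter. This coordinate
vanishes on the first and third polytopes, so that the maxima of $f$ on
them are multiples of $N$. By Lemma \ref{exterior}, the maximum on the
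second polytope is that of $i-N\sum_{s\in I}s$. It is attained for
$I=\{1,\ldots,a\}$ and $i=a$. Hence the maximum of $f$ on the polytope
of the summand $(j,a)$ is congruent to $a$ modulo $N$.

Among the elements of length $2m+1$ of the supports of all the $E_a$,
choose one that maximizes $f$. By the preceding congruence, it lies in
the support of exactly one $E_a$. By Lemma \ref{triangle}, it lies in
the support of $\Hom^*(X,X)$, contrary to \eqref{small}. This proves the
first assertion.

If $m=0$, it follows that $W_j=0$ for $j\neq i$. So every cohomology
module of $X$ is a sum of copies of $s_i$. There is only one of them,
for otherwise a non-zero map from the top one to the bottom one would
give a self-extension of negative degree. It is simple since
$\Hom^0(X,X)=k$.
\end{proof}

We call $i$ the \emph{peak} of $X$.

\subsection{The effect of a twist}

\begin{lemma}\label{step}
Let $X$ be spherical, let $i\in\bZ/N$, and let $m\geq1$ be such that
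$\ell(W_i(X))\leq m$ and $\ell(W_j(X))<m$ for all $j\neq i$. For
$e\in\bZ$, let $J_e$ be the set of initial exponents of the words of
length $m$ of $W_i(T_i^eX)$. Then, for all $e$:
\begin{enumerate}
\item $\ell(W_i(T_i^eX))\leq m$, and $\ell(W_j(T_i^eX))=\ell(W_j(X))$
for $j\neq i$.
\item The sets $J_e$ and $J_{e+1}+1$ have the same non-zero elements.
\item If $\ell(W_j(X))=m-1$ for exactly one $j\neq i$, then one of these
two sets contains $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The assertion on the $W_j$, $j\neq i$, follows from Lemma \ref{twist}.
Mark $T_i^eX$, give $T_i^{e+1}X$ the induced marking, and put
$$
W_j=W_j(T_i^eX),\qquad W'=W_i(T_i^{e+1}X).
$$
The summand $a=N$ is a subcomplex of $K_i^+$. So Lemma \ref{twist}
yields an exact triangle
$$
D^\vee\otimes W_i\to W'\to U\to D^\vee\otimes W_i,
$$
where $U$ is built from the $(\wedge^aV)^\vee\otimes W_{i+a}$, $0<a<N$.
By Lemmas \ref{triangle}, \ref{tensor} and \ref{exterior}, one has
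$\ell(U)\leq m$, and every word of length $m$ of $U$ has initial
exponent $-1$. Under the assumption of (3), such a word exists, by
Proposition \ref{minkowski} and Lemma \ref{triangle}. The words of
$D^\vee\otimes W_i$ are those of $W_i$ multiplied on the left by
$d^{-1}$.

Now apply Lemma \ref{triangle} to this triangle. It shows that
$\ell(W_i)\leq m$ if and only if $\ell(W')\leq m$, whence (1) by
induction on $|e|$. It also gives (2) and (3).
\end{proof}

Twisting away from the peak increases the length:

\begin{proposition}\label{ascent}
Let $X$ be spherical, and let $i$ be distinct from its peak. Then, for
any $e\neq0$, the object $T_i^eX$ has peak $i$ and length $\ell(X)+1$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{step} with $m=\ell(X)+1$. Then $J_0$ is empty, and (3)
gives $-1\in J_1$ and $0\in J_{-1}$. By (2), it follows that $-e\in J_e$
and $e-1\in J_{-e}$ for all $e\geq1$. So $J_e$ is non-empty for all
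$e\neq0$.
\end{proof}

On the other hand, a suitable twist at the peak decreases the length.

\begin{proposition}\label{descent}
Let $X$ be spherical, with peak $i$ and length $m\geq1$. Then
$\ell(T_i^eX)<m$ for some $e\in\bZ$.
\end{proposition}

\begin{proof}
Suppose not. Then all the sets $J_e$ of Lemma \ref{step} are non-empty.
Put $p_e=\min J_e$ and $q_e=\max J_e$. We claim that
\begin{equation}\label{parity}
p_{e+1}+q_{e+1}=p_e+q_e-1\qquad(e\in\bZ).
\end{equation}

To prove this, mark $T_i^eX$ and represent it by a finite complex $M$.
Put $W=H^*(M_i)$ and $W'=H^*(K_i^+(M))=W_i(T_i^{e+1}X)$. Both have
length $m$. We divide the summands $(j,a)$ of $K(M,M)$ into four
classes, all congruences being modulo $N$:
\begin{itemize}
\item[(0)] none of $j,j+1,\ldots,j+a$ is congruent to $i$;
\item[(1)] $j+a\equiv i$ and $0\leq a\leq N-1$;
\item[(2)] $j\equiv i$ and $1\leq a\leq N$;
\item[(3)] $j+b\equiv i$ for some $b$ with $0<b<a$.
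\end{itemize}
The maps $\partial'$ and $\partial''$ send $(j,a)$ to $(j,a+1)$ and to
$(j-1,a+1)$, so that they never decrease the class. We thus obtain a
filtration of $K(M,M)$, and $\Hom^*(M,M)$ is built from the cohomologies
$G_0,\ldots,G_3$ of its four quotients.

In the classes (0) and (3), neither $j$ nor $j+a$ is congruent to $i$.
Hence $G_0$ and $G_3$ have length at most $2m-1$.

The quotient of class (2) is $M_i^\vee\otimes K_i^+(M)$. That of class
(1) is $Q^\vee\otimes M_i$, where
$$
Q=\bigoplus_{a=0}^{N-1}\wedge^aV\otimes M_{i-a}[a]
$$
carries the Koszul differential. For $1\leq b\leq N$, the composition
$$
D\otimes(\wedge^bV)^\vee\to
\wedge^{N-b}V\otimes\wedge^bV\otimes(\wedge^bV)^\vee\to\wedge^{N-b}V
$$
is bijective, and colinear for every symmetry algebra. These maps carry
$\partial'$ to the Koszul differential, up to sign. So they identify
$D\otimes K_i^+(M)$ with a shift of $Q$. Therefore,
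$$
G_1\simeq(D\otimes W')^\vee\otimes W,\qquad G_2\simeq W^\vee\otimes W'.
$$

Both objects have length $2m$. By \eqref{small} and Lemma
\ref{triangle}, their supports have the same elements of length $2m$.
Thus $\Pi(G_1)=\Pi(G_2)$. We compute the maximum of the middle exponent
$k_m$ on each side, using Proposition \ref{minkowski}. By \eqref{dual},
the final exponent of $w^\vee$ is the opposite of the initial exponent
of $w$. We obtain
$$
-(p_{e+1}+1)+q_e=-p_e+q_{e+1},
$$
which is \eqref{parity}.

By \eqref{parity}, there is an $e$ such that $p_e+q_e=0$. If $q_e>0$,
then Lemma \ref{step} (2) shows that $J_{e+1}+1$ has minimum $p_e$ and
maximum $q_e$. If $q_e=0$, it shows that the non-empty set $J_{e+1}+1$
equals $\{0\}$. In both cases $p_{e+1}+q_{e+1}=-2$, whereas
\eqref{parity} gives $-1$. This is a contradiction.
\end{proof}

\subsection{Classification}

\begin{theorem}\label{classification}
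Every spherical object of $D^b(Y)$ has a unique expression
$$
X\simeq T_{i_1}^{e_1}\cdots T_{i_m}^{e_m}(s_j)[r],
$$
where the exponents are non-zero and consecutive terms of
$i_1,\ldots,i_m,j$ are distinct. One has $m=\ell(X)$, and the peak of
$X$ is the first term of that sequence.
\end{theorem}

\begin{proof}
By Propositions \ref{peak} and \ref{descent} and induction on the
length, $X$ is a shift of $g(s_j)$ for some $g\in\Gamma$. Write $g$ as a
reduced word in the $T_i$. A final power of $T_j$ only shifts $s_j$, and
may be removed. This proves existence.

The last assertion follows from Proposition \ref{ascent}, by induction
on $m$. So two expressions of $X$ have the same $m$ and the same first
index. If $m\geq1$, they have the same $e_1$: otherwise, a non-zero
power of $T_{i_1}$ would send an object of length $m-1$, with peak
distinct from $i_1$, to an object of length $m-1$, contrary to
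Proposition \ref{ascent}. Uniqueness follows by induction on $m$.
\end{proof}

\begin{corollary}\label{free}
The group $\Gamma$ is free on the $T_j$. It has exactly $N$ orbits on
the set of spherical objects modulo shifts. They are represented by the
$s_j$, and the stabilizer of $s_j$ is generated by $T_j$.
\end{corollary}

\begin{proof}
By Theorem \ref{classification}, a non-empty reduced word ending with a
power of $T_i$ moves the class of $s_j$, for any $j\neq i$. So $\Gamma$
is free. The other assertions restate the theorem.
\end{proof}

\section{Autoequivalences}

\subsection{The tree of spherical objects}

We will deduce from the classification that an autoequivalence sends the
collection of all the $s_j$ to one of its $\Gamma$-translates.

Consider the graph whose vertices are the elements of $\Gamma$ and the
spherical objects modulo shifts, where $g\in\Gamma$ is joined to the $N$
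objects $g(s_j)$. By Corollary \ref{free}, this is the Bass--Serre graph
of the free product of the groups $\langle T_j\rangle$. Hence it is a
tree (\cite{Serre} Chapter I). By \eqref{koszul}, one has
\begin{equation}\label{ext}
\Hom^*(s_j,s_{j+a})=(\wedge^aV)^\vee,
\text{ in cohomological degree }a\qquad(0<a<N).
\end{equation}

\begin{lemma}\label{adjacent}
Let $X$, $X'$ be spherical objects in distinct $\Gamma$-orbits modulo
shifts. If $\dim\Hom^*(X,X')=N$, then $X$ and $X'$ have a common
neighbor in the tree.
\end{lemma}

\begin{proof}
We may assume that $X=s_i$ and $X'=g(s_l)$, where $l\neq i$. Applying a
power of $T_i$, we may also assume that the peak of $X'$ is not $i$. It
suffices to show that $\ell(X')=0$.

Mark $X'$, and put $E=\Hom^*(s_i,X')$. This object is built from the
$(\wedge^aV)^\vee\otimes W_{i+a}(X')$, $0\leq a\leq N$. Exactly one of
them has length $\ell(X')+1$, and the others are shorter. By Lemma
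\ref{triangle}, we get $\ell(E)=\ell(X')+1$.

The object $s_l$ has an $\cO(\GL(V))$-model on whose part of degree $j$
every scalar $\zeta$ with $\zeta^N=1$ acts by $\zeta^{j-l}$. The
existence of such a model is preserved by the functors $T_j^{\pm1}$,
since these are given by cones of evaluation and coevaluation maps. So
$X'$ has such a model. This makes $E$ a representation of $\GL(V)$ on
which $\zeta$ acts by $\zeta^{i-l}$. In particular, $E$ has no non-zero
$\SL(V)$-invariants. As $\dim E=N$, it follows that $E$ is $V$ or its
dual, twisted by a character.

Hence the subgroup $\{\mathrm{diag}(1,\ldots,1,t)\}$ has only two
weights on $E$, and they are consecutive. Now two $F_0$-models $M$, $M'$
of $X'$ are isomorphic in $D^b(\cA^{F_0})$ up to a shift of heights,
since $\bigoplus_h\Hom^0(M,M'\langle h\rangle)$ is spanned by the
identity of $X'$. So the heights of $E$ given by the marking are also
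two consecutive integers. By \eqref{height}, this gives $\ell(E)\leq1$.
\end{proof}

\begin{proposition}\label{simples}
Let $\Theta$ be a $k$-linear exact autoequivalence of $\cD$. Then there
are unique $g\in\Gamma$, $c\in\bZ/N$ and $r\in\bZ$ such that
$\Theta(s_j)\simeq g(s_{j+c})[r]$ for all $j$.
\end{proposition}

\begin{proof}
The objects $X_j=\Theta(s_j)$ are spherical, so that $T_{X_j}\in\Gamma$
by Theorem \ref{classification}. Moreover,
$\Theta(T_jX)\simeq T_{X_j}(\Theta X)$ for every $X$. Thus $\Theta$ maps
each $\Gamma$-orbit into a $\Gamma$-orbit. The same holds for its
inverse, so that the $X_j$ lie in distinct orbits modulo shifts. By
\eqref{ext} and Lemma \ref{adjacent}, $X_j$ and $X_{j+1}$ have a common
neighbor $g_j\in\Gamma$, for every $j$.

The path $g_j,X_{j+1},g_{j+1},\ldots,X_{j-1},g_{j-1}$ avoids $X_j$ and
joins two of its neighbors. In a tree, this forces $g_j=g_{j-1}$. So all
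the $g_j$ are equal to one element $g$, and
$X_j\simeq g(s_{\nu(j)})[r_j]$ for a permutation $\nu$ of $\bZ/N$ and
integers $r_j$.

By \eqref{ext}, one has $\nu(j+1)-\nu(j)=\pm1$. This difference is
constant, since $\nu$ is injective. If $N\geq3$ and it equals $-1$, then
the cohomological degrees in \eqref{ext} give $r_{j+1}-r_j=N-2$ for all
$j\in\bZ/N$, which is absurd. So $\nu$ is a translation, and then
\eqref{ext} gives $r_{j+1}=r_j$. Uniqueness follows from Corollary
\ref{free}.
\end{proof}

\subsection{Structure of the group}

\begin{theorem}\label{group}
Every element of $\Aut D^b(Y)$ is uniquely of the form
$g\,\tau^cf_*[r]$, where $g\in\Gamma$, $c\in\bZ/N$, $f\in\Aut(Y)$ and
$r\in\bZ$. This yields an isomorphism
$$
\Aut D^b(Y)\simeq\bZ\times(\bZ*\bZ/N)\times\Aut(Y),
$$
where the free factors are generated by $T_0$ and $\tau$.
\end{theorem}

\begin{proof}
Let $\Theta\in\Aut D^b(Y)$. It preserves $\cD$, the triangulated
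subcategory generated by the spherical objects. By Proposition
\ref{simples}, it fixes every $s_j$ after composition with the inverse
of a unique element $g\tau^c[r]$. So we consider the subgroup $\Aut^0$
of those $\Theta$ that fix every $s_j$.

Let $\Theta\in\Aut^0$ and $P=\Theta(\Lambda)$. We claim that $P$ is a
projective module. One has $\Hom^i(P,s_j)=0$ for all $j$ and all
$i\neq0$. By considering a minimal projective resolution, this shows
that the localization of $P$ at the vertex of $\Spec R$ is a projective
module in degree $0$. Over the complement $U$ of the vertex, $\Lambda$
is the endomorphism algebra of a vector bundle. So the localization of
$P$ at a point of $U$ corresponds to a non-zero perfect complex over a
local ring, with no self-extensions of positive degree. Such a complex
is a shifted free module. The shift is locally constant on $\Spec R$,
which is connected. This proves the claim.

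Thus $\Theta$ is given by an invertible $\Lambda$-bimodule $B$, and it
induces an automorphism of the center $R$ of $\Lambda$. Any automorphism
of $\Spec R$ fixes the vertex, its unique singular point, and hence
lifts to $Y$. We obtain a homomorphism
$$
\Aut^0\to\Aut(\Spec R)=\Aut(Y).
$$
It has the section $f\mapsto f_*$. Indeed, $f_*$ fixes the relatively
ample generator $\cO_Y(1)$ of $\Pic(Y)$, hence every summand of the
tilting bundle, hence every $s_j$.

If $\Theta$ lies in the kernel, then $B$ is central over $R$. So $B|_U$
is the tensor product of $\Lambda|_U$ with a line bundle on $U$.
Moreover, $B$ is determined by $B|_U$, as it is reflexive over $R$.
Since $\Pic(U)\simeq\bZ/N$, there are at most $N$ such bimodules. They
are accounted for by the powers of $\tau$, of which only the identity
fixes the $s_j$. Hence $\Aut^0=\Aut(Y)$, and the first assertion is
proved.

Each $f_*$ commutes with the $T_j$, since it fixes the $s_j$. It
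commutes with $\tau$, since the commutator lies in the kernel just
considered. Finally, $\tau T_j\tau^{-1}=T_{j+1}$ and $\Gamma$ is free on
the $T_j$. So $\Gamma\rtimes\langle\tau\rangle$ is the free product of
$\langle T_0\rangle$ and $\langle\tau\rangle$.
\end{proof}

It remains to express $\tau$ in geometric terms. The formula below is
well known (see \cite{BM} for $n=2$).

\begin{corollary}\label{geometric}
One has $\tau^{-1}=T_{\cO_Z}\circ(-\otimes\cO_Y(1))$. Hence the factor
$\bZ*\bZ/N$ is generated by $T_{\cO_Z}$ and $-\otimes\cO_Y(1)$. It acts
transitively on the spherical objects modulo shifts.
\end{corollary}

\begin{proof}
Let $0\leq j<n$. By Bott's formula,
$\Hom^*(\cO_Z,\Omega^j_Z(j+1))=\wedge^{j+1}V$ lies in degree $0$. The
evaluation map is surjective, with kernel $\Omega_Z^{j+1}(j+1)$. So the
functor $T_{\cO_Z}\circ(-\otimes\cO_Y(1))$ sends $s_{-j}$ to $s_{-j-1}$.
It also sends $s_{-n}=\cO_Z(-1)[n]$ to $T_{\cO_Z}(\cO_Z)[n]=s_0$. Since
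it is $R$-linear, it equals $\tau^{-1}$ by the proof of Theorem
\ref{group}. The last assertion follows from Theorem
\ref{classification}, as $\tau$ permutes the $s_j$ transitively.
\end{proof}

\end{document}
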